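\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Inhomogeneous Gaussian Tensors: Comparison, Operator Norms and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the expected supremum of a Gaussian tensor with independent entries and arbitrary variances over any sign-invariant set of test vectors, up to factors that depend only on the order. For matrices, this leads to a proof of the conjecture of Adamczak, Prochno, Strzelecka and Strzelecki on $\ell_p\to\ell_q$ norms, for all $1\le p,q\le\infty$. For tensors, it shows that the expected spectral norm is comparable to the expected largest Euclidean norm of a fiber, which extends the theorem of Lata{\l}a, van Handel and Youssef to every order. We prove the same for arbitrary centered i.i.d.\ entries. The proofs are built on the level-set scheme of the Kahn-Szemer\'edi argument for sparse random tensors. We give two applications: (i) concentration of inhomogeneous random hypergraphs in terms of expected degrees, (ii) tensor sparsification by non-uniform sampling.
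\end{abstract}

\maketitle

\section{Introduction}

Norms of random matrices with independent entries are a basic tool in high-dimensional probability, convex geometry and statistics. For i.i.d.\ Gaussian entries, Chevet's inequality \cite{chevet} gives the order of the expected operator norm between any two normed spaces. Much less is known when the variances differ. For the spectral norm, Lata{\l}a conjectured that the expectation is comparable to that of the largest Euclidean norm of a row or column. This was proved by Lata{\l}a, van Handel and Youssef \cite{LHY}, building on \cite{BH,vH}.

Gu\'edon, Hinrichs, Litvak and Prochno \cite{GHLP} raised the corresponding question for $\ell_p\to\ell_q$ norms with $p\le 2\le q$. Adamczak, Prochno, Strzelecka and Strzelecki \cite{APSS} then conjectured a dimension-free formula for all $1\le p,q\le\infty$. They proved it up to logarithms of the dimensions, and exactly in some endpoint cases. Lata{\l}a and Strzelecka \cite{LS} settled the range $p\le2\le q$. To our knowledge the other ranges have remained open. We prove the whole conjecture, and we derive it from a comparison theorem that holds for tensors of any order.

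We work with real order-$k$ tensors of size $n\times\dots\times n$, where $k,n\ge 2$. The Gaussian results cover other shapes by padding with zeros. For $x=(x_1,\dots,x_k)\in(\R^n)^k$ and a tuple $\bi=(i_1,\dots,i_k)\in[n]^k$, we write
\[
x^{\bi}:=x_{1,i_1}\cdots x_{k,i_k},\qquad T(x):=\sum_{\bi}T_{\bi}\,x^{\bi}.
\]

\begin{definition}[Norms, fibers and slices]
For $\mathbf p=(p_1,\dots,p_k)\in[1,\infty]^k$, let
\[
\|T\|_{\mathbf p}:=\sup\{|T(x)|:\ \|x_r\|_{p_r}\le 1\text{ for all }r\in[k]\}.
\]
The \textit{spectral norm} $\|T\|$ is the case $\mathbf p=(2,\dots,2)$. A \textit{fiber in direction $r$} is obtained by fixing every index except $i_r$, and a \textit{slice} by fixing one index. We denote by $M(T)$ the largest Euclidean norm of a fiber of $T$.
\end{definition}

For $k\ge 3$, even the spectral norm has resisted a sharp analysis. The proofs in \cite{BH,LHY} use traces of powers, which are not available for tensors. Van Handel \cite{vH} proposed a geometric route for matrices: compare the quadratic form with a process that has one Gaussian variable per row. Slepian's lemma gives this comparison with an error term that is too large in general. For tensors with entrywise standard deviations $A=(a_{\bi})$, Boedihardjo \cite{Boe} obtained the bound $C_k(M(A)+\log^2(n)\max|a_{\bi}|)$. Lucca and Pesenti \cite{LP} improved the bounds for sparse tensors, and extended Seginer's theorem on i.i.d.\ matrices \cite{Seg} to tensors under a moment equivalence assumption. We know of no earlier two-sided bound for general variances when $k\ge3$.

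Our starting point is the Kahn-Szemer\'edi argument \cite{FKS,FO}, in the form that Zhou and Zhu \cite{ZZ} developed for sparse random tensors. It needs no traces. The coordinates of the test vectors are sorted into dyadic level sets, which cut the tuples into blocks. Each block is controlled by a union bound over the possible level sets, and the contributions are summed using the mass carried by each level. For Bernoulli tensors with $np\ge c\log n$, this gives the bound $\sqrt{np}\log^{k-2}(n)$, and the same authors later removed the logarithm \cite{ZZ2}. Tikhomirov \cite{Tik} has also used the entropy of level sets to adapt the argument to sparse embeddings.

We keep this scheme and change three things. First, we rank coordinates by the variance of their slice, and we choose the level sets from small families supplied by the majorizing measure theorem. Second, all tuples with the same lowest level form a single block. Third, we bound a block uniformly in the test vectors without a net, so that only the index sets enter the union bound. The result is the comparison sought in \cite{vH}, with no error term, for every order and every set of test vectors.

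\section{Main results}

Throughout, $g_{\bi}$ and $g_i$ are independent standard Gaussian variables, $A=(a_{\bi})$ is deterministic, and $G_A:=(a_{\bi}g_{\bi})$. The letters $C,c$ denote absolute positive constants, and subscripts on $C$ or $\asymp$ indicate dependence on parameters. We write $p^*$ for the conjugate exponent of $p$. For a finite array $\beta$ whose absolute values in decreasing order are $\beta_1^\downarrow\ge\beta_2^\downarrow\ge\cdots$, let
\[
\|\beta\|_{\log}:=\max_j\beta_j^\downarrow\sqrt{\log(j+1)}.
\]

\subsection{Comparison}

The contribution of the slice $\{\bi:i_r=i\}$ to $G_A(x)$ has standard deviation
\begin{equation}\label{eq:u}
u_{r,i}(x):=\Big(\sum_{\bi:\,i_r=i}a_{\bi}^2(x^{\bi})^2\Big)^{1/2}.
\end{equation}
Our first result says that each slice may be replaced by a single Gaussian variable.

\begin{theorem}\label{thm:comp}
Let $K\subset(\R^n)^k$ be nonempty and bounded, and let
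\[
W_r:=\E\sup_{x\in K}\sum_{i=1}^n|g_i|\,u_{r,i}(x),\qquad r\in[k].
\]
Then
\begin{equation}\label{eq:upper}
\E\sup_{x\in K}|G_A(x)|\le C\sqrt{\log k}\,\sum_{r=1}^kW_r .
\end{equation}
If $K$ is invariant under changing the sign of any coordinate, then also
\begin{equation}\label{eq:lower}
\E\sup_{x\in K}|G_A(x)|\ge\frac13\max_{r\in[k]}W_r .
\end{equation}
\end{theorem}

\begin{remark}
Let $X,Y$ be finite-dimensional spaces whose norms are invariant under sign changes. For $k=2$, Theorem~\ref{thm:comp} gives, with absolute constants,
\begin{equation}\label{eq:chevet}
\E\|G_A\|_{X\to Y}\asymp
\E\sup_{\|x\|_X\le1}\Big\|\Big(g_i\Big(\sum_ja_{ij}^2x_j^2\Big)^{1/2}\Big)_i\Big\|_Y
+\E\sup_{\|y\|_{Y^*}\le1}\Big\|\Big(g_j\Big(\sum_ia_{ij}^2y_i^2\Big)^{1/2}\Big)_j\Big\|_{X^*}.
\end{equation}
When all $a_{ij}=1$, this is Chevet's estimate for such spaces.
\end{remark}

\subsection{Operator norms of matrices}

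Let $A$ be an $m\times n$ matrix and $1\le p,q\le\infty$. Define
\[
D_1:=\sup_{\|x\|_p\le1}\Big\|\Big(\Big(\sum_ja_{ij}^2x_j^2\Big)^{1/2}\Big)_i\Big\|_q,\qquad
D_2:=\sup_{\|y\|_{q^*}\le1}\Big\|\Big(\Big(\sum_ia_{ij}^2y_i^2\Big)^{1/2}\Big)_j\Big\|_{p^*}.
\]
Thus $D_1^2$ is the $\ell_{p/2}\to\ell_{q/2}$ norm of the matrix of variances. Define also
\[
b_j:=\sup_{\|y\|_{q^*}\le1}\|(a_{ij}y_i)_i\|_2,\qquad d_i:=\sup_{\|x\|_p\le1}\|(a_{ij}x_j)_j\|_2 .
\]
By H\"older's inequality, $b_j$ is the $\ell_{2q/(2-q)}$ norm of column $j$ if $q<2$, and its $\ell_\infty$ norm otherwise. Likewise, $d_i$ is the $\ell_{2p/(p-2)}$ norm of row $i$ if $p>2$, and its $\ell_\infty$ norm otherwise. The following is the statement conjectured in \cite{APSS}.

\begin{theorem}\label{thm:pq}
For all $1\le p,q\le\infty$ and all $m\times n$ matrices $A$,
\[
\E\|G_A\|_{\ell_p^n\to\ell_q^m}\asymp_{p,q}D_1+D_2+
\begin{cases}
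\E\max_{i,j}|a_{ij}g_{ij}| & \text{if } p\le2\le q,\\
\|b\|_{\log} & \text{if } p\le q\le2,\\
\|d\|_{\log} & \text{if } 2\le p\le q,\\
0 & \text{if } q<p.
\end{cases}
\]
\end{theorem}

\subsection{Spectral norm of tensors}

The norm of a tensor is at least the dual norm of each of its fibers. For Gaussian tensors this lower bound has the right order, whatever the variances are.

\begin{theorem}\label{thm:fiber}
Let $\mathbf p\in[1,2]^k$, and let $M_r$ be the largest $\ell_{p_r^*}$ norm of a fiber of $G_A$ in direction $r$. Then
\begin{equation}\label{eq:fiber}
\max_r\E M_r\le\E\|G_A\|_{\mathbf p}\le C\sqrt{\log k}\,\sum_{r=1}^k\E M_r .
\end{equation}
In particular,
\begin{equation}\label{eq:spectral}
\E\|G_A\|\asymp_k\E M(G_A)\asymp_k M(A)+\|A\|_{\log}.
\end{equation}
\end{theorem}

\begin{remark}
For $k=2$, \eqref{eq:spectral} is the theorem of \cite{LHY}. The constant in \eqref{eq:fiber} does not depend on $\mathbf p$. By conditioning, \eqref{eq:fiber} also holds when $A$ is random and independent of $(g_{\bi})$, so it covers all Gaussian mixtures.
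\end{remark}

For identically distributed entries, the level sets of the test vectors themselves suffice. A split into light and heavy tuples then gives Seginer's theorem for every order, without the moment assumption of \cite{LP}.

\begin{theorem}\label{thm:iid}
Let $T$ be an order-$k$ tensor of size $n\times\dots\times n$ with i.i.d.\ centered entries. Then
\[
\E M(T)\le\E\|T\|\le C_k\,\E M(T).
\]
\end{theorem}

\section{Applications}

\subsection{Inhomogeneous random hypergraphs}

Theorem~\ref{thm:fiber} yields a tensor version of the Bandeira-van Handel inequality \cite{BH}.

\begin{corollary}\label{cor:bounded}
Let $T$ have independent centered entries with $|T_{\bi}|\le R$. Suppose that the variances in every fiber sum to at most $\sigma^2$. Then for every $s>0$, with probability at least $1-n^{-s}$,
\[
\|T\|\le C_k\big(\sigma+R\sqrt{(1+s)\log n}\big).
\]
\end{corollary}

Consider the adjacency tensor $T$ of a directed hypergraph in which each hyperedge $\bi$ appears independently with probability $p_{\bi}$. Let $\Delta$ be the largest sum of the $p_{\bi}$ over a fiber, that is, the largest expected degree of a $(k-1)$-tuple. Corollary~\ref{cor:bounded} gives
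\[
\|T-\E T\|=O_k\big(\sqrt{\Delta+\log n}\big)
\]
with high probability. Here $\Delta$ takes the place of the parameter $n\max p_{\bi}$ of \cite{ZZ}. It is much smaller, for instance, for a random subhypergraph of a sparse host.

\subsection{Tensor sparsification}

Let $B$ be a deterministic tensor, and let $\rho_f$ be the $\ell_1$ norm of its fiber $f$. In the spirit of the matrix sampling scheme of \cite{AKL}, fix $\varepsilon>0$ and set
\[
p_{\bi}:=\min\Big\{1,\ |B_{\bi}|\Big(\varepsilon^{-2}\max_{f\ni\bi}\rho_f+\varepsilon^{-1}\sqrt{\log n}\Big)\Big\}.
\]
Independently for each $\bi$, let $\tilde B_{\bi}=B_{\bi}/p_{\bi}$ with probability $p_{\bi}$, and $\tilde B_{\bi}=0$ otherwise.

\begin{corollary}\label{cor:sparse}
With probability at least $1-n^{-s}$, we have $\|\tilde B-B\|\le C_k\varepsilon\sqrt{1+s}$. The expected number of nonzero entries of $\tilde B$ is at most $\varepsilon^{-2}\sum_f\rho_f^2+\varepsilon^{-1}\sqrt{\log n}\sum_{\bi}|B_{\bi}|$.
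\end{corollary}

\section{Proof of Theorem \ref{thm:comp}}\label{sec:comp}

We call the elements of $\V:=[k]\times[n]$ \textit{vertices}, and identify a tuple $\bi$ with the vertex set $\{(r,i_r):r\in[k]\}$. Then $x$ and $u(x)$ are vectors in $\R^{\V}$, and $x^{\bi}=\prod_{v\in\bi}x_v$.

\subsection{One block of tuples}

A polynomial family with $D$ parameters often behaves like a set of $e^{O(D)}$ points, as in Warren's count of sign patterns \cite{War}. We need the following form of this principle, and we prove it directly.

\begin{lemma}[Block bound]\label{lem:block}
Let $S\subset\V$, let $\mathcal E$ be a set of tuples contained in $S$, and let $\lambda>0$. With probability at least $1-e^{-\lambda}$, every $x\in\R^{\V}$ satisfies
\[
\Big|\sum_{\bi\in\mathcal E}a_{\bi}g_{\bi}x^{\bi}\Big|\le2\sqrt{|S|\log(k+1)+\lambda}\ \Big(\sum_{\bi\in\mathcal E}a_{\bi}^2(x^{\bi})^2\Big)^{1/2}.
\]
\end{lemma}

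\begin{proof}
Write $t=(a_{\bi}x^{\bi})_{\bi\in\mathcal E}$. The Hermite polynomials satisfy $e^{gs-s^2/2}=\sum_{m\ge0}H_m(g)s^m/m!$, with absolute convergence, and $\E H_m(g)H_l(g)=m!\,\one\{m=l\}$. Multiply these expansions over $\bi\in\mathcal E$ and collect equal monomials in $x$. This gives
\[
\exp\Big(\langle g,t\rangle-\frac{\|t\|_2^2}2\Big)=\sum_{\nu\in\mathbb Z_{\ge0}^S}c_\nu x^\nu,\qquad
c_\nu:=\sum_{m\to\nu}\ \prod_{\bi\in\mathcal E}\frac{H_{m_{\bi}}(g_{\bi})\,a_{\bi}^{m_{\bi}}}{m_{\bi}!}.
\]
Here $m\to\nu$ means that $m\in\mathbb Z_{\ge0}^{\mathcal E}$ and $\sum_{\bi\ni v}m_{\bi}=\nu_v$ for all $v\in S$. In that case $\|\nu\|_1=k\|m\|_1$. By orthogonality,
\[
s_\nu:=\E c_\nu^2=\sum_{m\to\nu}\ \prod_{\bi\in\mathcal E}\frac{a_{\bi}^{2m_{\bi}}}{m_{\bi}!},
\]
and $c_\nu=0$ whenever $s_\nu=0$. Let $\rho=k/(k+1)$ and
\[
Y:=\sum_{\nu:\,s_\nu>0}\rho^{\|\nu\|_1}\frac{c_\nu^2}{s_\nu}.
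\]
The variable $Y$ does not depend on $x$, and $\E Y\le(1-\rho)^{-|S|}=(k+1)^{|S|}$. By Markov's inequality, $\log Y\le L:=|S|\log(k+1)+\lambda$ with probability at least $1-e^{-\lambda}$. By the Cauchy-Schwarz inequality,
\[
\exp\big(2\langle g,t\rangle-\|t\|_2^2\big)\le Y\sum_\nu\rho^{-\|\nu\|_1}s_\nu x^{2\nu}=Y\exp\big(\rho^{-k}\|t\|_2^2\big).
\]
Since $\rho^{-k}\le3$, on the event above we have $2\langle g,t\rangle\le L+4\|t\|_2^2$ for all $x$. Replacing $x_1$ by $\theta x_1$ replaces $t$ by $\theta t$. Optimizing over $\theta\in\R$ gives $|\langle g,t\rangle|\le2\sqrt L\,\|t\|_2$.
\end{proof}

\subsection{Level sets}

The exact level sets of the vectors $u(x)$ may be too numerous for a union bound. We replace them by approximate ones, using Talagrand's theorem \cite[Chapter 2]{Tal}.

\begin{lemma}[Majorizing measure theorem]\label{lem:mm}
For every nonempty finite $U\subset\R^N$ there are nonempty sets $U_j\subset U$, $j\ge0$, with $|U_j|\le2^{2^j}$ and
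\[
\max_{u\in U}\sum_{j\ge0}2^{j/2}\min_{w\in U_j}\|u-w\|_2\le C\,\E\max_{u\in U}\langle g,u\rangle .
\]
\end{lemma}

\begin{lemma}[Few level sets]\label{lem:levels}
Let $U\subset[0,\infty)^{\V}$ be nonempty and finite, and let $W=\E\max_{u\in U}\sum_v|g_v|u_v$. One can assign to each $u\in U$ a chain $\emptyset=S_{-1}\subset S_0\subset S_1\subset\cdots$, eventually equal to $\V$, such that:
\begin{enumerate}
\item $|S_j|\le2^{j+1}$;
\item the sequence $(S_0,\dots,S_j)$ takes at most $2^{2^{j+1}}$ values as $u$ ranges over $U$;
\item $\sum_{j\ge0}2^{j/2}\|u\one_{\V\setminus S_{j-1}}\|_2\le CW$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_ju$ be a point of the set $U_j$ of Lemma~\ref{lem:mm} that is nearest to $u$. Obtain $S_j$ from $S_{j-1}$ by adding the positions of the $\min\{2^j,|\V|\}$ largest coordinates of $\pi_ju$, with ties broken by a fixed order. Then (1) and (2) hold.

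Let $\tau_j(w)$ be the Euclidean distance from $w$ to the set of vectors with at most $2^j$ nonzero coordinates. This function is $1$-Lipschitz, so
\begin{equation}\label{eq:tail}
\|u\one_{\V\setminus S_j}\|_2\le\|u-\pi_ju\|_2+\tau_j(\pi_ju)\le2\|u-\pi_ju\|_2+\tau_j(u).
\end{equation}
Extend $u^\downarrow$ by zeros. Grouping its coordinates dyadically gives $\tau_j(u)\le\sum_{l\ge j}2^{l/2}u^\downarrow_{2^l}$, and hence
\[
\sum_{j\ge0}2^{j/2}\tau_j(u)\le4\sum_{l\ge0}2^lu^\downarrow_{2^l}\le8\|u\|_1 .
\]
We also have $\|u\|_2\le\|u\|_1\le\sqrt{\pi/2}\,W$ and $\E\max_{u\in U}\langle g,u\rangle\le W$. Now (3) follows from \eqref{eq:tail} and Lemma~\ref{lem:mm}.
\end{proof}

\subsection{Summing over levels}

We prove \eqref{eq:upper}. By continuity and monotone convergence, we may assume that $K$ is finite. Apply Lemma~\ref{lem:levels} to $U=\{u(x):x\in K\}$, for which $W\le\sum_rW_r$. Given $x\in K$, use the chain of $u(x)$ to partition the tuples into the blocks
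\[
\mathcal E_j:=\{\bi:\ \bi\subset S_j,\ \bi\not\subset S_{j-1}\},\qquad j\ge0 .
\]
Every tuple in $\mathcal E_j$ has a vertex outside $S_{j-1}$. Therefore, by \eqref{eq:u},
\begin{equation}\label{eq:blockvar}
\sum_{\bi\in\mathcal E_j}a_{\bi}^2(x^{\bi})^2\le\|u(x)\one_{\V\setminus S_{j-1}}\|_2^2 .
\end{equation}

Fix $\lambda>0$. For each $j$ and each possible pair $(S_{j-1},S_j)$, apply Lemma~\ref{lem:block} to $S_j$ and $\mathcal E_j$ with parameter $\lambda+2^{j+2}$. The total failure probability is at most
\[
e^{-\lambda}\sum_{j\ge0}(2/e^2)^{2^{j+1}}\le e^{-\lambda}.
\]
If no failure occurs, then \eqref{eq:blockvar} and Lemma~\ref{lem:levels} show that for all $x\in K$,
\begin{align*}
|G_A(x)|&\le\sum_{j\ge0}2\sqrt{2^{j+1}\log(k+1)+2^{j+2}+\lambda}\ \|u(x)\one_{\V\setminus S_{j-1}}\|_2\\
&\le C\big(\sqrt{\log k}+\sqrt\lambda\big)W .
\end{align*}
Integrating this tail bound gives \eqref{eq:upper}.

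\subsection{Lower bound}

Let $K$ be sign-invariant, and put $Z=\E\sup_KG_A(x)=\E\sup_K|G_A(x)|$. Fix $r$. For a fixed $x\in K$, optimizing over the signs of the coordinates of $x_r$ gives
\[
Z\ge\E\sum_i\Big|\sum_{\bi:\,i_r=i}a_{\bi}g_{\bi}x^{\bi}\Big|=\sum_i\E|g_i|\,u_{r,i}(x).
\]
The triangle inequality in each slice gives
\[
\sum_i\big(u_{r,i}(x)-u_{r,i}(y)\big)^2\le\E\big(G_A(x)-G_A(y)\big)^2,
\]
so $\E\sup_K\sum_ig_iu_{r,i}(x)\le Z$ by the Sudakov-Fernique inequality. By symmetrization,
\[
W_r\le Z+\E\sup_K\sum_i(|g_i|-\E|g_i|)\,u_{r,i}(x)\le Z+2\,\E\sup_K\sum_ig_iu_{r,i}(x)\le3Z.
\]
This proves \eqref{eq:lower} and finishes the proof of Theorem~\ref{thm:comp}.

\section{Proof of Theorem \ref{thm:pq}}

\subsection{Reduction to a diagonal problem}

We use a standard estimate for maxima; see \cite{vH}.

\begin{lemma}\label{lem:max}
If $F_j$ is a $\beta_j$-Lipschitz function of a standard Gaussian vector for each $j$, then
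\[
\E\max_jF_j\le\max_j\E F_j+C\|\beta\|_{\log}.
\]
Moreover, $\E\max_j|\beta_jg_j|\asymp\|\beta\|_{\log}$.
\end{lemma}

\begin{proof}
Order the $\beta_j$ decreasingly. Gaussian concentration gives $\Prob(F_j>\E F_j+t\|\beta\|_{\log})\le(j+1)^{-t^2/2}$. Summing over $j$ and integrating over $t\ge2$ proves both upper bounds. The lower bound follows from $\E\max_{l\le j}|g_l|\ge c\sqrt{\log(j+1)}$.
\end{proof}

For $h\in\R^m$, define
\[
\Phi(h):=\sup_{\|x\|_p\le1}\Big\|\big(h_i\sqrt{w_i(x)}\big)_i\Big\|_q,\qquad w_i(x):=\sum_ja_{ij}^2x_j^2 .
\]
This is a seminorm, it is nondecreasing in each $|h_i|$, and $\Phi(\one)=D_1$. Let $\Phi'$ be the same function for $(A^{\mathsf T},q^*,p^*)$ in place of $(A,p,q)$. This substitution exchanges $D_1$ with $D_2$, and $b$ with $d$. By \eqref{eq:chevet},
\begin{equation}\label{eq:reduction}
\E\|G_A\|_{\ell_p^n\to\ell_q^m}\asymp\E\Phi(g)+\E\Phi'(g).
\end{equation}

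Jensen's inequality gives $\E\Phi(g)\ge\sqrt{2/\pi}\,D_1$. Since $\Phi(g)\ge\max_id_i|g_i|$, we also have $\E\Phi(g)\ge c\|d\|_{\log}$. The same arguments apply to $\Phi'$, and the operator norm dominates every entry. This proves all lower bounds in Theorem~\ref{thm:pq}. For the upper bounds we show the following.

\begin{lemma}\label{lem:phi}
\leavevmode
\begin{enumerate}
\item If $q<p$, then $\E\Phi(g)\le C_{p,q}D_1$.
\item If $p\le\min\{2,q\}$ and $q<\infty$, then $\E\Phi(g)\le C_q(D_1+\|b\|_{\log})$.
\item If $2<p\le q$, or if $q=\infty$, then $\E\Phi(g)\le C_{p,q}(D_1+\|d\|_{\log})$.
\end{enumerate}
\end{lemma}

We first check that Lemma~\ref{lem:phi} and \eqref{eq:reduction} imply the theorem.
\begin{itemize}
\item If $q<p$, then $p^*<q^*$, and (1) applies to both $\Phi$ and $\Phi'$.
\item If $p\le2\le q$, then (2) or (3) applies to each of $\Phi$ and $\Phi'$. Each of $b,d$ lists absolute values of entries of $A$ in distinct positions. Hence $\|b\|_{\log},\|d\|_{\log}\le\|A\|_{\log}\le C\,\E\max|a_{ij}g_{ij}|$.
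\item If $p\le q<2$, apply (2) to $\Phi$ and (3) to $\Phi'$. Both produce the term $\|b\|_{\log}$.
\item If $p\le q=2$, the theorem lists two formulas, and it remains to show $\|A\|_{\log}\le C(D_1+\|b\|_{\log})$. Normalize $D_1+\|b\|_{\log}=1$. At most $e^{1/t^2}$ columns contain an entry of absolute value at least $t$, and each contains at most $t^{-2}$ such entries. There are thus at most $e^{2/t^2}$ of them in total, as required.
\end{itemize}
The range $2\le p\le q$ follows by transposition. The rest of this section proves Lemma~\ref{lem:phi}.

\subsection{The case $q<p$}

Let $1/s=1/q-1/p$. Take disjoint sets $I_1,\dots,I_N\subset[m]$, and let $x^{(l)}$ attain the supremum in $\Phi(\one_{I_l})$. Given $\theta\ge0$ with $\|\theta\|_p\le1$, put $x_j=\max_l\theta_l|x_j^{(l)}|$. Then $\|x\|_p\le1$ and $w_i(x)\ge\theta_l^2w_i(x^{(l)})$, so $D_1^q\ge\sum_l\theta_l^q\Phi(\one_{I_l})^q$. Optimizing over $\theta$ gives
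\begin{equation}\label{eq:superadd}
\sum_{l=1}^N\Phi(\one_{I_l})^s\le D_1^s .
\end{equation}

Let $I$ contain each row independently with probability $\delta$. Apply \eqref{eq:superadd} to a uniformly random assignment of the rows to $N=\lfloor1/\delta\rfloor$ classes. Each class stochastically dominates $I$, so $\E\Phi(\one_I)\le N^{-1/s}D_1\le(2\delta)^{1/s}D_1$. Since $\Prob(|g_1|>t)\le e^{-t^2/2}$,
\[
\E\Phi(g)\le\int_0^\infty\E\Phi(\one_{\{i:|g_i|>t\}})\,dt\le2D_1\int_0^\infty e^{-t^2/(2s)}\,dt\le C\sqrt s\,D_1 .
\]

\subsection{The cases $p\le\min\{2,q\}$ and $q=\infty$}

If $q=\infty$, then $\Phi(g)=\max_id_i|g_i|$, and Lemma~\ref{lem:max} applies.

Let $p\le\min\{2,q\}$ and $q<\infty$. We claim that $\Phi(h)\le\max_j\|(a_{ij}h_i)_i\|_q$. For $q\ge2$, this follows from the triangle inequality in $\ell_{q/2}$ and $\sum_jx_j^2\le1$. For $q\le2$, it follows from $w_i(x)^{q/2}\le\sum_j|a_{ij}x_j|^q$ and $\sum_j|x_j|^q\le1$. The function $h\mapsto\|(a_{ij}h_i)_i\|_q$ is $b_j$-Lipschitz, and its Gaussian mean is at most $C\sqrt q\,\|(a_{ij})_i\|_q\le C\sqrt q\,D_1$. Lemma~\ref{lem:max} gives (2).

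\subsection{The case $2<p\le q<\infty$}

Here we use level sets a second time. Put $\alpha=p/2$, $\beta=q/2$ and $\gamma=\alpha^*$, so that $1<\alpha\le\beta$. Delete the zero rows, order the others so that $d_1\ge d_2\ge\cdots$, and normalize $D_1+\|d\|_{\log}=1$. Since $d_i\le D_1$,
\[
L_i:=d_i^{-2}\ge\max\{1,\log(i+1)\}.
\]
The vector $v_i:=(L_ia_{ij}^2)_j$ is nonnegative and $\|v_i\|_\gamma=1$. For $z\in[0,\infty)^n$, let
\[
\kappa_i(z):=\langle v_i,z\rangle^\beta/L_i .
\]
With $z_j=x_j^2$ we have $w_i(x)^{q/2}=L_i^{1-\beta}\kappa_i(z)$. So $D_1\le1$ implies
\begin{equation}\label{eq:mean}
\sum_iL_i^{1-\beta}\kappa_i(z)\le\|z\|_\alpha^\beta\qquad\text{for all }z\ge0 .
\end{equation}

\subsubsection*{Truncation}
Let $\Gamma=\max\{1,\max_id_i|g_i|\}$ and $\psi_i=\min\{g_i^2,\ L_i^{1-\beta}|g_i|^q\}$. Then $\E\Gamma\le C$ by Lemma~\ref{lem:max}, and $L_i^{1-\beta}|g_i|^q\le\Gamma^{q-2}\psi_i$. Hence
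\begin{equation}\label{eq:trunc}
\Phi(g)^q\le\Gamma^{q-2}\sup_{z\ge0,\ \|z\|_\alpha\le1}\ \sum_i\kappa_i(z)\psi_i .
\end{equation}
Let $A_q=\E|g_1|^qe^{g_1^2/4}<\infty$. The inequality $e^y\le1+ye^y$ gives
\begin{equation}\label{eq:mgf}
\E e^{\psi_i/4}\le\exp\big(A_qL_i^{1-\beta}\big).
\end{equation}

\subsubsection*{Encoding the level sets}
Fix $z\ge0$ with $\|z\|_\alpha\le1$. Then $\kappa_i(z)\le1$, and we set
\[
I_l:=\{i:\ 2^{-l}<\kappa_i(z)\le2^{1-l}\},\qquad l\ge1 .
\]
Let $\lambda_{i,l}=(2^{-l}L_i)^{1/\beta}$, so that $\lambda_{i,l}<\langle v_i,z\rangle\le1$ for $i\in I_l$. For any finite set $Q$ of pairs $(i,l)$, define
\[
\theta_Q:=\sum_{(i,l)\in Q}\lambda_{i,l}^{\alpha-1}v_i,\qquad z_Q:=\theta_Q^{\gamma-1},\qquad
J_l(Q):=\{i:\ \kappa_i(z_Q)\ge2^{-l}\},
\]
where the power is taken coordinatewise. These objects do not depend on $z$, and they increase with $Q$.

\begin{lemma}\label{lem:code}
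There is a set $P$ of pairs such that, with $P_l=\{(i,l')\in P:l'\le l\}$,
\[
I_l\subset J_l(P_l)\ \text{ for all }l,\qquad\|z_P\|_\alpha\le C_p,\qquad\sum_{(i,l)\in P}2^{-l}L_i\le C_p .
\]
\end{lemma}

\begin{proof}
We use a variant of the $p$-norm perceptron \cite{GLS}. Start with $P=\emptyset$. Go through $l=1,2,\dots$ and through the rows $i\in I_l$. Add $(i,l)$ to $P$ whenever $\langle v_i,z_P\rangle<\lambda_{i,l}$. Since $(\alpha-1)(\gamma-1)=1$, after such an addition we have $z_P\ge\lambda_{i,l}v_i^{\gamma-1}$, and so $\langle v_i,z_P\rangle\ge\lambda_{i,l}$. This proves $I_l\subset J_l(P_l)$.

Consider one addition and write $\lambda=\lambda_{i,l}$. It increases $\langle\theta_P,z\rangle$ by at least $\lambda^\alpha$. For $y,t\ge0$ we have
\[
(y+t)^\gamma\le y^\gamma+\gamma2^{\gamma-1}(ty^{\gamma-1}+t^\gamma).
\]
So the addition increases $\|\theta_P\|_\gamma^\gamma$ by at most
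\[
\gamma2^{\gamma-1}\big(\lambda^{\alpha-1}\langle v_i,z_P\rangle+\lambda^\alpha\big)\le\gamma2^\gamma\lambda^\alpha,
\]
where $z_P$ is evaluated before the addition. At the end, $\Lambda:=\sum_{(i,l)\in P}\lambda_{i,l}^\alpha$ satisfies
\[
\Lambda\le\langle\theta_P,z\rangle\le\|\theta_P\|_\gamma\le(\gamma2^\gamma\Lambda)^{1/\gamma}.
\]
As $\gamma>1$, both $\Lambda$ and $\|z_P\|_\alpha^\alpha=\|\theta_P\|_\gamma^\gamma$ are at most $C_p$. Finally, $2^{-l}L_i=\lambda_{i,l}^\beta\le\lambda_{i,l}^\alpha$ for $(i,l)\in P$.
\end{proof}

\subsubsection*{Union bound}
For $Q\subset[m]\times[l]$, let $h_l(Q)=l+\sum_{(i,l')\in Q}(2L_i+l-l')$. Then
\[
\sum_{l\ge1}\sum_{Q\subset[m]\times[l]}e^{-h_l(Q)}\le\sum_{l\ge1}e^{-l}\prod_{i\ge1}\prod_{j\ge0}\big(1+(i+1)^{-2}e^{-j}\big)\le C.
\]
By \eqref{eq:mgf} and independence, the variable
\[
Y:=\sum_{l\ge1}\sum_{Q\subset[m]\times[l]}\exp\Big(\sum_{i\in J_l(Q)}\big(\psi_i/4-A_qL_i^{1-\beta}\big)-h_l(Q)\Big)
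\]
satisfies $\E Y\le C$. Each exponent in this sum is at most $\log_+Y$. So for every $z$, with $P$ from Lemma~\ref{lem:code},
\begin{equation}\label{eq:three}
\sum_i\kappa_i(z)\psi_i\le\sum_{l\ge1}2^{1-l}\sum_{i\in J_l(P_l)}\psi_i
\le8\sum_{l\ge1}2^{-l}\Big(A_q\sum_{i\in J_l(P)}L_i^{1-\beta}+h_l(P_l)+\log_+Y\Big).
\end{equation}
By \eqref{eq:mean} and Lemma~\ref{lem:code},
\begin{align*}
\sum_{l\ge1}2^{-l}\sum_{i\in J_l(P)}L_i^{1-\beta}&\le2\sum_iL_i^{1-\beta}\kappa_i(z_P)\le2\|z_P\|_\alpha^\beta\le C_{p,q},\\
\sum_{l\ge1}2^{-l}h_l(P_l)&=2+\sum_{(i,l')\in P}2^{-l'}(4L_i+2)\le C_p .
\end{align*}
Together with \eqref{eq:trunc} and \eqref{eq:three}, this gives
\[
\Phi(g)^q\le C_{p,q}\Gamma^{q-2}(1+\log_+Y)\le C_{p,q}(\Gamma+\log_+Y)^q .
\]
Therefore $\E\Phi(g)\le C_{p,q}$. This proves Lemma~\ref{lem:phi} and Theorem~\ref{thm:pq}.

\section{Proof of Theorem \ref{thm:fiber}}

The lower bound in \eqref{eq:fiber} follows by taking $k-1$ of the test vectors to be coordinate vectors. For the upper bound, apply Theorem~\ref{thm:comp} to the product of the unit balls. Fix $r$ and put $q=p_r^*\ge2$. Write a tuple as $(i,f)$, where $i=i_r$ and $f$ lists the other indices, and let $x^f$ be the product of the corresponding $k-1$ coordinates. Since $\mathbf p\in[1,2]^k$, we have $\sum_f(x^f)^2\le1$. By H\"older's inequality and the triangle inequality in $\ell_{q/2}$,
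\[
\sum_i|g_i|u_{r,i}(x)\le\Big\|\sum_f(x^f)^2\,(a_{i,f}^2g_i^2)_i\Big\|_{q/2}^{1/2}\le\max_fY_f,\qquad Y_f:=\|(a_{i,f}g_i)_i\|_q .
\]
Each $Y_f$ has the law of the $\ell_q$ norm of the fiber $f$ of $G_A$, and these fibers are independent. With $\Sigma=\sum_f\Prob(Y_f>t)$, we get
\[
\Prob\big(\max_fY_f>t\big)\le\min\{1,\Sigma\}\le2(1-e^{-\Sigma})\le2\,\Prob(M_r>t).
\]
Thus $W_r\le2\,\E M_r$. This proves \eqref{eq:fiber} and the first relation in \eqref{eq:spectral}.

The Euclidean norm of a fiber of $G_A$ has mean between $\sqrt{2/\pi}$ and $1$ times that of the same fiber of $A$. Its Lipschitz constant is the largest absolute entry of that fiber of $A$. Parallel fibers are disjoint, so Lemma~\ref{lem:max} gives $\E M_r\le M(A)+C\|A\|_{\log}$. It also gives $\E M(G_A)\ge\E\max|a_{\bi}g_{\bi}|\ge c\|A\|_{\log}$. The second relation in \eqref{eq:spectral} follows.

\section{Proof of Theorem \ref{thm:iid}}

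Only the upper bound needs proof. We use the convex concentration inequality \cite[Theorem 6.10]{BLM}: if $F$ is a convex $1$-Lipschitz function of independent variables with values in $[-R,R]$, then
\begin{equation}\label{eq:convex}
\Prob(F>\E F+t)\le e^{-t^2/(8R^2)},\qquad t>0 .
\end{equation}

\subsection{Truncation and discretization}

Multiplying the entries by independent signs leaves $M(T)$ unchanged and decreases $\E\|T\|$ by a factor of at most $2$. So we may assume that the entries are symmetric and that $\E M(T)=1$.

Write $T=T'+T''$, where $T''$ keeps the entries of absolute value greater than $4$. By Markov's inequality, $\Prob(T''=0)\ge3/4$. Considering the disjoint events on which exactly one entry of $T''$ is nonzero, we obtain
\[
1\ge\E\max_{\bi}|T_{\bi}|\ge\frac34\sum_{\bi}\E|T''_{\bi}|\ge\frac34\,\E\|T''\| .
\]
By \eqref{eq:convex}, $\E M(T')^2\le C$. After rescaling $T'$, it suffices to prove $\E\|T\|\le C_k$ for symmetric entries with $\E M(T)^2\le1$. In particular, $\E T_{\bi}^2\le1/n$.

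Let $s_0=\lceil\log_4n\rceil+2$, so that $16n\le4^{s_0}\le64n$. Let $\mathcal T$ be the set of vectors in the Euclidean unit ball whose coordinates all lie in $\{\pm2^{-s}:s=0,\dots,s_0\}$. If $\|y\|_2\le1/4$, round each $|y_i|$ up to the nearest such value. The resulting vector has norm at most $1/2+1/4$, and $y$ is a convex combination of its sign changes. By multilinearity,
\begin{equation}\label{eq:net}
\|T\|\le4^k\max_{x\in\mathcal T^k}T(x).
\end{equation}

For $x\in\mathcal T^k$, let $N_s$ be the number of vertices $v\in\V$ with $|x_v|=2^{-s}$. Then $\sum_s4^{-s}N_s\le k$. Put $\mu_{\bi}=\min_{v\in\bi}|x_v|$. We call $\bi$ \textit{light} if $|T_{\bi}x^{\bi}|\le\mu_{\bi}^2$, and \textit{heavy} otherwise. In contrast to \cite{ZZ}, the cutoff depends on the lowest level of the tuple.

\subsection{Light tuples}

Let $Z_s(x)$ be the sum of $T_{\bi}x^{\bi}$ over the light tuples with $\mu_{\bi}=2^{-s}$. It depends on $x$ only through the vector $x^{(s)}$ obtained by setting to zero the coordinates of absolute value less than $2^{-s}$. The variable $4^sZ_s(x)$ is a sum of independent symmetric terms bounded by $1$, of total variance at most
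\[
\frac{16^s}n\sum_{\bi:\,\mu_{\bi}=2^{-s}}(x^{\bi})^2\le\frac{4^sN_s}n .
\]
A centered variable $\xi$ with $|\xi|\le1$ satisfies $\E e^{\ell\xi}\le\exp(e^\ell\,\E\xi^2)$ for $\ell>0$. Take $\ell_s=s_0-s+1$. Since $e^{\ell_s}4^s/n\le256$,
\[
\E\exp\big(\ell_s4^sZ_s(x)\big)\le e^{256N_s}.
\]
Define
\[
h_s(x):=s+4kne^{-2\ell_s}+\sum_{l\le s}N_l\,(2\ell_s+s-l).
\]
Summing over the distinct vectors $x^{(s)}$, one vertex at a time, gives
\[
\sum_{x^{(s)}}e^{-h_s(x)}\le\exp\big(-s-4kne^{-2\ell_s}\big)\Big(1+2e^{-2\ell_s}\sum_{j\ge0}e^{-j}\Big)^{kn}\le e^{-s}.
\]
Hence $Y:=\sum_s\sum_{x^{(s)}}\exp(\ell_s4^sZ_s(x)-256N_s-h_s(x))$ satisfies $\E Y\le2$. For all $x\in\mathcal T^k$,
\begin{equation}\label{eq:light}
\sum_{s=0}^{s_0}Z_s(x)\le\sum_{s=0}^{s_0}\frac{256N_s+h_s(x)+\log_+Y}{\ell_s4^s}\le C(k+\log_+Y).
\end{equation}
The last step uses $n4^{-s}e^{-2\ell_s}\le(4/e^2)^{\ell_s}$ and $\sum_s4^{-s}\sum_{l\le s}N_l(2+s-l)\le C\sum_l4^{-l}N_l\le Ck$.

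\subsection{Heavy tuples}

Dividing $x^{\bi}$ by $\mu_{\bi}$ removes one of its factors, up to sign. Therefore
\begin{equation}\label{eq:heavy}
\sum_{\bi\text{ heavy}}|T_{\bi}x^{\bi}|\le\sum_{\bi}\frac{T_{\bi}^2(x^{\bi})^2}{\mu_{\bi}^2}
\le\sum_{r=1}^k\sum_{\bi}T_{\bi}^2\prod_{r'\ne r}x_{r',i_{r'}}^2\le kM(T)^2 .
\end{equation}
Combining \eqref{eq:net}, \eqref{eq:light} and \eqref{eq:heavy} gives $\E\|T\|\le Ck4^k$. This proves Theorem~\ref{thm:iid}.

\section{Proof of Corollaries \ref{cor:bounded} and \ref{cor:sparse}}

Let $T$ be as in Corollary~\ref{cor:bounded}. Symmetrization and Jensen's inequality give $\E\|T\|\le\sqrt{2\pi}\,\E\|G_T\|$, where the Gaussian variables are independent of $T$. Applying \eqref{eq:spectral} conditionally on $T$, we get
\[
\E\|T\|\le C_k\big(\E M(T)+R\sqrt{\log n}\big).
\]
The norm of each fiber has mean at most $\sigma$. By \eqref{eq:convex} and a union bound over the $kn^{k-1}$ fibers, $\E M(T)\le\sigma+CR\sqrt{k\log n}$. Applying \eqref{eq:convex} to $\|T\|$ proves Corollary~\ref{cor:bounded}.

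For Corollary~\ref{cor:sparse}, take $T=\tilde B-B$. Its entries vanish when $p_{\bi}\in\{0,1\}$. Otherwise $|T_{\bi}|\le|B_{\bi}|/p_{\bi}\le\varepsilon/\sqrt{\log n}$, and $\E T_{\bi}^2\le B_{\bi}^2/p_{\bi}\le\varepsilon^2|B_{\bi}|/\rho_f$ for every fiber $f$ through $\bi$. So Corollary~\ref{cor:bounded} applies with $\sigma=\varepsilon$ and $R=\varepsilon/\sqrt{\log n}$. The bound on $\sum_{\bi}p_{\bi}$ follows from $\sum_{\bi}|B_{\bi}|\max_{f\ni\bi}\rho_f\le\sum_f\rho_f^2$.

\section{Conclusions}

We have reduced the supremum of an inhomogeneous Gaussian tensor over a sign-invariant set to a problem with one Gaussian variable per slice. We solved that problem for all $\ell_p\to\ell_q$ norms of matrices and for the spectral norm of tensors.

The method does not give sharp constants. For the spectral norm of matrices, the moment method of \cite{BH} identifies the leading constant, which the majorizing measure theorem cannot do. We have also not optimized the dependence on $p,q$ in Theorem~\ref{thm:pq}, although the constants in \eqref{eq:chevet} are absolute.

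Our upper bounds pass to weighted Rademacher entries by the contraction principle, but they need not be sharp there. It would be interesting to find a two-sided analogue of Theorem~\ref{thm:comp} for that model.

\end{document}
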